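# Bernoulli geodesic flows on ℂP² and on all stably parallelizable manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Burns and Gerber [BG94, Question 0.1] asked whether every closed manifold of dimension at least two carries a Riemannian metric whose geodesic flow is ergodic for the Liouville measure. Negative and nonpositive curvature give aspherical examples (see [An], [RRW]). Beyond these, the answer was known to be positive for:

- surfaces (Donnay [Do]);
- 3-manifolds (Katok–Burns [KB]);
- products of manifolds of dimension at most three (Burns–Gerber [BG94]);
- products of standard spheres (Burns–Gedeon–Ruan [BGR], October 2026).

The last paper singles out ℂP² as an open case. We settle that case, and the question for all manifolds with stably trivial tangent bundle.

**Theorem A.** *Every closed connected stably parallelizable manifold of dimension $n\ge2$ carries a $C^\infty$ metric whose geodesic flow is Bernoulli, and in particular ergodic.*

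This class contains all exotic spheres [KM], all compact connected Lie groups of dimension at least two, and all closed hypersurfaces of $\mathbb R^{n+1}$. It is closed under products and connected sums, so Theorem A contains the theorem of [BGR]. Boundaries of regular neighbourhoods of 2-complexes give examples with any finitely presented fundamental group, in every dimension $n\ge4$.

**Theorem B.** *The same conclusion holds for $\mathbb{CP}^2$, and for every connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$.*

We do not answer the question for all manifolds. For instance, K3 and $\mathbb{CP}^3$ are not covered.

**Method.** Our construction resembles that of Donnay and Visscher [DV]. They build a surface from flat parallel sheets joined by tubes, confine the curvature to standard rotationally symmetric pieces, and check a cone condition piece by piece, using a finite horizon pattern to force encounters with those pieces. In §3 we iterate a sheets-and-tubes construction over the dimension, and find that it produces every stably parallelizable manifold. In §6 finite horizon patterns, an idea we take from [DV], destroy the first integrals of a toric metric.

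The caps we use are Donnay's [Do]. Their products with other factors come from [KB, BG94], and chains of coupling tubes appear in [BGR]. Unlike [BGR], we do not need to prove that the set of rank one vectors is connected. We show instead that supports of invariant sets are invariant under parallel transport. This use of holonomy is inspired by rank rigidity [EH].

## 2. Scatterers and block manifolds

Fix $n$. Choose a smooth concave function $u$ on $[0,\infty)$ with $u(r)=r$ near $0$, $u'>0$ on $[0,r_0)$, and $u=\pi/2$ on $[r_0,\infty)$. Put $r_1=(6n+1)r_0$ and $r_2=r_1+1$. For an integer $k\ge1$, choose a smooth $f$ with
$$f=\sin u\ \text{ on }[0,r_1],\qquad f''>0\ \text{ on }(r_1,r_2),\qquad f'=k/4\ \text{ on }[r_2,\infty).$$
A *model surface* $S$ is the plane with the metric $dr^2+f(r)^2d\alpha^2$, or a rescaling of it. Its *scatterer* $D=\{r<r_2\}$ consists of the *cap* $\{r\le r_0\}$, a flat cylinder, and a negatively curved annulus.

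Outside $D$, the surface is part of a flat cone of angle $k\pi/2$. We fix there a parallel *cross*, that is, an unordered pair of orthogonal lines. A scatterer can replace any round disc about a point of cone angle $k\pi/2$ in a flat surface, including a regular point ($k=4$).

**Lemma 2.1.** *Suppose a geodesic enters the cap with radial speed $\sigma>0$, and let $J$ be a Jacobi field along it.*

1. *The geodesic leaves the cap after time at most $6r_0/\sigma$.*
2. *The value of $\langle J,J'\rangle$ at exit is at least its value at entry.*
3. *If $J'=0$ at entry, then $J'=0$ at exit, and $|J|$ has the same value at both times.*

*Proof.* Assume unit speed, and let $c=f^2\dot\alpha$, so that $\sigma^2=1-c^2$. By symmetry and continuity, assume $0<c<1$. Define $r_c$ by $f(r_c)=c$. Concavity of $f$ gives $f-c\ge(1-c)(r-r_c)/(r_0-r_c)$ on $[r_c,r_0]$. The passage time is therefore
$$2\int_{r_c}^{r_0}\frac{f\,dr}{\sqrt{f^2-c^2}}\le\frac{4r_0}{\sqrt{1-c}}\le\frac{6r_0}{\sigma}.$$

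Write $1/u'=a(\rho)$ with $\rho=f(r)$. The function $a$ is nondecreasing. Substituting $\rho^{-2}=c^{-2}\cos^2\psi+\sin^2\psi$, the total change of $\alpha$ is
$$\Delta(c)=2\int_c^1\frac{c\,a(\rho)\,d\rho}{\rho\sqrt{(\rho^2-c^2)(1-\rho^2)}}=2\int_0^{\pi/2}a(\rho(c,\psi))\,d\psi .$$
Hence $\Delta'\ge0$.

For a variation through unit speed geodesics, $\langle J,J'\rangle=\delta\alpha\,\delta c$ on the boundary circle. The passage adds $\Delta'(c)\,\delta c^2$ to this. If $\delta c=0$, the normal part of $J$ only changes sign. Tangential Jacobi fields satisfy (2) and (3) trivially. ∎

A *block manifold* is a Riemannian manifold with an atlas of isometries onto open subsets of products $S_1\times\dots\times S_m\times\mathbb R^l$, where the $S_i$ are model surfaces. Near a point with $x_i\notin\overline{D_i}$, we may trade $S_i$ for two Euclidean coordinates along its cross. We require that near each point, after all such trades, transition maps only permute the factors and apply isometries to the factors $\mathbb R$.

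Each tangent space is then an orthogonal sum of well-defined *blocks*: the planes $T_{x_i}S_i$ with $x_i\in D_i$, the lines of the crosses with $x_i\notin D_i$, and the coordinate lines.

A *wall* is a closed two-sided hypersurface that is locally a level set of a Euclidean coordinate. Hypersurfaces are in *general position* if at each point the conormals of those passing through it are independent.

Consider finitely many walls in general position. By compactness, their signed distance functions are, on thin collars, locally distinct Euclidean coordinates. Thus intersections of walls are block manifolds with product neighbourhoods, and the remaining walls cut out walls in them.

**Lemma 2.2.** *Let $\Gamma$ be a smoothly embedded line in an open square centred at the origin. Suppose it agrees with two perpendicular half-axes outside a compact set. Then the square has a block structure, standard outside a compact set, in which $\Gamma$ is locally a level set of a Euclidean coordinate.*

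*Proof.* Remove $(-2,2)^2$ from the plane. Attach a $2\times2$ square by two opposite sides to $\{2\}\times[-1,1]$ and $[-1,1]\times\{2\}$, without twisting. Two holes remain, of perimeters $4$ and $12$. Fill them with a $1\times1$ and a $3\times3$ square.

The result is a square-tiled plane. The two half-axes and the midline of the attached square form a straight line that avoids the cone points. Replace small discs about the cone points by scatterers, and rescale. By the Schoenflies theorem, a diffeomorphism that is the identity outside a compact set carries this line to $\Gamma$. ∎

## 3. Sheets and tubes

**Theorem 3.1.** *Let $\Sigma_1,\dots,\Sigma_k$ be closed hypersurfaces in general position in $\mathbb R^d$. Then $\mathbb R^d$ has a block structure in which all of them are walls.*

*Proof.* We use induction on $d$; the case $d=1$ is trivial. We may deform the hypersurfaces through families in general position. Indeed, such a deformation comes from an ambient isotopy, obtained by patching local lifts of the parameter direction.

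Write $\Sigma_a=F_a^{-1}(0)$, where $0$ is a regular value and $F_a=1$ outside a compact set. Write points as $(x,t)\in\mathbb R^{d-1}\times\mathbb R$, and regard $F=(F_1,\dots,F_k)$ as a path of tuples $F(\cdot,t)$. Call a tuple *regular* if at each point the entries that vanish have independent differentials. A path of regular tuples sweeps out hypersurfaces in general position. All functions below stay bounded away from zero near infinity.

**Step 1: critical times.** Choose the linear function $t$ generically. Then it is Morse on each $\Sigma_A=\bigcap_{a\in A}\Sigma_a$, and no critical point of $t|_{\Sigma_A}$ lies on a further hypersurface. Small vertical translations near the critical points make the critical values distinct. The tuple $F(\cdot,t)$ is regular except at these values.

Let $(x_*,t_*)$ be a critical point on $\Sigma_A$. There is a relation $\sum_{a\in A}m_a\,d_xF_a=0$ there, unique up to scale, and all $m_a$ are nonzero. Pick $b\in A$ and normalize $m_b=1$.

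Let $h$ be a tuple $C^2$-close to $F(\cdot,t_*)$. The restriction of $h_b$ to $\{h_a=0:\ a\in A\setminus\{b\}\}$ has a unique critical point near $x_*$. Let $\kappa(h)$ be its critical value. Then $h$ is regular exactly when $\kappa(h)\neq0$. By Lagrange multipliers, the derivative of $\kappa$ at $F(\cdot,t_*)$ is $\dot h\mapsto\sum m_a\dot h_a(x_*)$. The same formula at nearby tuples shows that a path sweeps out hypersurfaces in general position exactly when it crosses $\{\kappa=0\}$ transversally.

Let $e=\pm e_b$, with the sign of $\frac d{dt}\kappa(F(\cdot,t))$ at $t_*$, and put $F^*(x,t)=F(x,t_*)+(t-t_*)e$. Choose a cutoff $0\le\chi\le1$, equal to $1$ near $t_*$ and supported in $|t-t_*|<\eta$, with $|(t-t_*)\chi'|\le\eta$.

For $0\le\lambda\le1$, the $t$-derivative of $F+\lambda\chi(F^*-F)$ on this interval is within $O(\eta)$ of a convex combination of $\partial_tF(\cdot,t_*)$ and $e$. So for small $\eta$ these paths cross $\{\kappa=0\}$ once, transversally. We may therefore assume that $F=F^*$ on an interval about each critical time.

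**Step 2: one hypersurface moves at a time.** A *move* changes one entry of a tuple by a nowhere vanishing function. Each critical interval is now a single move.

Subdivide the remaining time finely. Pass from one subdivision tuple to the next by changing the entries in turn, each in two moves $h_a\to h_a+\epsilon\to h_a'$, where $\epsilon>\sup|h_a'-h_a|$ is small. We get regular tuples $h^0,\dots,h^m$ at times $t_0<\dots<t_m$, and $h^0$ and $h^m$ have no zeros.

On $[t_{j-1},t_j]$ replace $F$ by
$$h^{j-1}+\beta_j(t)(h^j-h^{j-1}).$$
Here $\beta_j$ rises smoothly from $0$ to $1$, is constant near the endpoints, and has $\beta_j'>0$ where $0<\beta_j<1$. The linear homotopy from $F$ to this path preserves general position. On critical intervals it still crosses $\{\kappa=0\}$ transversally, and elsewhere its tuples are $C^1$-close to a compact family of regular ones.

Each move introduces one new function. Add small generic constants to these functions, so that all their zero sets together are in general position. By induction, give $\mathbb R^{d-1}$ a block structure in which these zero sets are walls. Give $\mathbb R^d$ the product structure.

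**Step 3: flat sheets joined by tubes.** Suppose move $j$ changes entry $b$. During this move the other hypersurfaces are vertical. The moving one is $\{w(x)=\beta_j(t)\}$, where $w=h_b^{j-1}/(h_b^{j-1}-h_b^j)$.

The sets $V_0=\{w=0\}$ and $V_1=\{w=1\}$ are disjoint walls. Deform $w$, keeping these two regular level sets fixed, so that $w-i$ is a signed distance to $V_i$ near $V_i$.

Let $\beta_j(\tau)=1/2$. Deform the curve $w=\beta_j(t)$ in the $(w,t)$-plane to the step that rises along $w=0$, crosses along $t=\tau$, and rises along $w=1$, with its two corners slightly rounded. To do so, interpolate linearly between the two curves, both parametrized by $w+t$. No intermediate curve is vertical where $0<w<1$, so general position is preserved.

Now $\Sigma_b$ consists of a horizontal sheet and vertical tubes over $V_0$ and $V_1$. It satisfies the wall condition except at the rounded corners. Each corner has a neighbourhood $V_i\times(\text{small square})$. In it, $\Sigma_b=V_i\times\Gamma$ with $\Gamma$ as in Lemma 2.2, and every other hypersurface is a wall of $V_i$ times the whole square.

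These neighbourhoods, over all moves, can be taken pairwise disjoint. Apply Lemma 2.2 to each square. All the $\Sigma_a$ become walls. ∎

## 4. An ergodicity criterion

Let $M$ be a closed Riemannian $n$-manifold, with geodesic flow $g^t$ on $SM$, generator $X$, and Liouville measure $\mu$. We write tangent vectors to $SM$ as Jacobi data $\xi=(J,J')$ and use the Sasaki metric. The bundle $\mathcal H_v=v^\perp\oplus v^\perp$ is invariant and carries the invariant symplectic form $\omega$. Put $Q(\xi)=\langle J,J'\rangle$. Adding a multiple of $X$ to $\xi$ does not change $Q$.

Assume that $M_0\subset M$ is open and satisfies:

- **(D1)** $M_0$ is connected and nonpositively curved, and almost every geodesic meets it.
- **(D2)** If a geodesic is in $M_0$ at times $a<b$, then $\langle J,J'\rangle(a)\le\langle J,J'\rangle(b)$ for every Jacobi field $J$. Equality implies $|J(a)|=|J(b)|$.
- **(D3)** The holonomy group of $M_0$ is transitive on unit vectors.

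Let $U=SM|_{M_0}$. In $U$ we have $\frac d{dt}Q\ge|J'|^2$.

Define the *neutral space* $N(v)\subset\mathcal H_v$ to consist of the vectors for which $Q$ has the same value at all times when the orbit is in $U$. It is a common kernel of semidefinite forms, hence a linear space. Over $U$, its elements have the form $(J,0)$.

**Results quoted.** Let $E^s$ and $E^u$ be the sums of the Oseledets spaces with negative and positive exponents. We use the following facts, and their analogues for $E^u$. The first two allow zero exponents [Pe, PS, BP].

- Almost every $w$ lies on a smooth immersed stable leaf $W^s(w)$ tangent to $E^s$. The flow permutes the leaves. Points of a leaf are forward asymptotic, and its tangent vectors tend to zero under $Dg^t$.
- The leaves are absolutely continuous. A set of full measure has full leaf volume in almost every leaf. The leaves that meet a given transversal transversally in a given null subset have null union.
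- An ergodic smooth contact flow on a closed manifold, with nonzero exponents on the contact distribution, is Bernoulli [KB].

We say *typical* for points in a suitable invariant set of full measure. Let $A$ be an invariant set of positive measure, and let $K=\operatorname{supp}(\mu|_A)$. By Hopf's argument, for typical $w\in A$, almost every point of $W^s(w)$ is a typical point of $A$. In particular $W^s(w)\subset K$.

The next two lemmas adapt arguments of [Wo] and of [BG89, KB], respectively.

**Lemma 4.1.** *For typical $w\in U$, the spaces $L^s=E^s\oplus N$ and $L^u=E^u\oplus N$ are Lagrangian in $\mathcal H_w$, with $Q\le0$ on $L^s$ and $Q\ge0$ on $L^u$. Moreover $Q$ is negative definite on every tangent space of $W^s(w)\cap U$, and positive definite on every tangent space of $W^u(w)\cap U$.*

*Proof.* Every orbit in $W^s(w)$ returns to $U$ at arbitrarily large times. For $\xi$ tangent to the leaf, $Q(Dg^t\xi)$ is nondecreasing along those times and tends to zero. So $Q(\xi)\le0$. Equality would make $J'=0$ and $|J|$ constant at those times, forcing $\xi=0$. The unstable case is symmetric.

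By (D2), the exponents on $N$ vanish. Hence $E^s$ and $E^u$ lie in the symplectic complement $N^\omega=\{(J,J'):J'\perp N\}$, and $L^s,L^u$ are isotropic. The form $Q$ descends to $N^\omega/N$, which gives the sign statements. Its signature there is $(m,m)$, where $m=n-1-\dim N$.

By finite dimensionality, there are times $a<b$ in $U$ between which $Q$ increases strictly on all vectors outside $N$. This remains true if $a$ is slightly decreased. So, for some integer $l$, the orbit spends a positive amount of time in the set of $v\in U$ for which
$$Q(Dg^t\xi)\ge Q(\xi)+|Q(\xi)|/l\quad\text{for all }\xi\in N(v)^\omega$$
holds for some $t\in(0,l]$ with $g^tv\in U$.

By Birkhoff's theorem, a typical such orbit visits this set with positive frequency. So every vector of $N^\omega$ with $Q>0$ grows exponentially. Thus $\dim E^s=\dim E^u\ge m$, and $L^s,L^u$ are Lagrangian. ∎

**Lemma 4.2.** *Let $B\subset U$ be compact and contain no forward half-orbit, and let $w\in B$ be typical. Let $c(s)=g^{\tau(s)}\bar c(s)$, $0\le s<1$, be a smooth path in $B$, where $\bar c$ is a path in $W^s(w)$, $\bar c(0)=w$ and $\tau(0)=0$. Suppose that $\int|Q(\dot c)|^{1/2}ds<\infty$.*

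*Then there is $T$ such that $\tau<T$, and $g^T\bar c$ has finite length and stays in a compact subset of the leaf $W^s(g^Tw)\cap U$.*

*Proof.* The orbit of $w$ spends positive time in $U\setminus B$. By recurrence there are $\rho>0$ and times $T_k\to\infty$ with the following property: the closed $\rho$-ball $\Delta_k$ about $g^{T_k}w$ in $W^s(g^{T_k}w)\cap(U\setminus B)$, for the metric $-Q$, is compact.

Consider the maximal initial interval on which $g^{T_k}\bar c$ stays in $\Delta_k$. On it $\tau\ne T_k$, because $\Delta_k$ misses $B$. So $\tau<T_k$ there, and (D2) gives
$$|Q(Dg^{T_k}\dot{\bar c})|\le|Q(\dot c)|.$$
The left side tends to zero pointwise. By dominated convergence, the $(-Q)$-length of this initial piece is less than $\rho/2$ for large $k$. The piece is therefore the whole path. ∎

Now let $A$ and $K$ be as above. A *test function at $v\in K\cap U$* is a smooth function $\varphi$ whose restriction to $K$ has a local maximum at $v$. Only $d\varphi_v$ will matter, so we may assume that the maximum is strict.

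**Lemma 4.3.** *For each test function at $v$ there are typical $w_k\in A$ with $w_k\to v$ and $\|d\varphi|_{E^s(w_k)}\|\to0$. The same holds for $E^u$.*

*Proof.* Take a small closed ball $B$ about $v$. Take a typical $w\in A$ so close to $v$ that $\varphi(w)$ exceeds all values of $\varphi$ on $K\cap\partial B$. Follow the unit speed gradient line of $\varphi|_{W^s(w)}$ as long as the gradient has norm greater than $\epsilon$.

This path lies in $K$ and increases $\varphi$. So it stays in $B$ and has finite length. By Lemma 4.2 with $\tau=0$, it stays in a compact part of the leaf. It therefore reaches a point $w'$ where the gradient has norm at most $\epsilon$. Since $\varphi(w')\ge\varphi(w)$, we have $w'\to v$ as $w\to v$. Finally, perturb $w'$ within its leaf to a typical point. ∎

**Lemma 4.4.** *Let $\varphi$ be a test function at $v$. Suppose that $\|d\varphi|_{L^s}\|\to0$ along one sequence of typical points tending to $v$, and $\|d\varphi|_{L^u}\|\to0$ along another. Then $d\varphi_v$ vanishes on all horizontal vectors $(J,0)$.*

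*Proof.* Let $\eta\in\mathcal H_v$ be the $\omega$-dual of $d\varphi|_{\mathcal H_v}$. Pass to limits $L^-$ and $L^+$ of the two sequences of Lagrangians. Since $d\varphi$ vanishes on both, $\eta\in L^-\cap L^+$.

By Lemma 4.1 and continuity, $Q(Dg^t\eta)$ is both $\le0$ and $\ge0$ for small $|t|$. Differentiating shows that $\eta$ is horizontal. So $d\varphi(J,0)=\omega(\eta,(J,0))=0$ for $J\perp v$. Also $d\varphi(X)=0$, because $K$ is invariant. ∎

**Lemma 4.5** (Bony [Bo]). *Let $Y$ be a smooth vector field on an open set $O\subset U$. If $d\varphi_v(Y)=0$ for all test functions at all $v\in K\cap O$, then an integral curve of $Y$ that meets $K$ stays in $K$.*

*Proof.* Work in coordinates. Let $c(t)$ be the curve and $z$ a point of $K$ nearest to $c(t)$. The test function $-|c(t)-\cdot\,|^2$ gives $\langle Y(z),c(t)-z\rangle=0$. So the upper right derivative of $\operatorname{dist}(c,K)^2$ is at most $2\langle Y(c)-Y(z),c-z\rangle\le C\operatorname{dist}(c,K)^2$. Apply Gronwall's inequality, and repeat for $-Y$. ∎

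We apply this to horizontal lifts of vector fields on $M_0$, whose flows are parallel transport. With (D1) and (D3) we obtain:

> **(∗)** If the hypothesis of Lemma 4.4 holds for all test functions at all points of $K\cap U$, then $K\supset U$.

**Theorem 4.6.** *If (D1)–(D3) hold and $N=0$ almost everywhere, then the geodesic flow is Bernoulli.*

*Proof.* The exponents on $\mathcal H$ are nonzero by Lemma 4.1. By Lemma 4.3 and (∗), the support of every invariant set of positive measure contains $U$.

Take a typical $w\in U$. Choose coordinates $(a,b)\in\mathbb R^{n-1}\times\mathbb R^n$ centred at $w$ in which $\{a=0\}$ is a piece of the weak unstable leaf of $w$. The closed cone $\{Q\le0\}\subset\mathcal H_w$ meets $E^u\oplus\mathbb RX$ only at zero. So on a small ball about $w$, all vectors tangent to stable leaves satisfy $|\dot b|\le C|\dot a|$.

For typical $z$ near $w$, lift the segment from $a(z)$ to $0$ to the leaf $W^s(z)$. The lift stays in the ball, and by Lemma 4.2 it extends to the endpoint. Thus $W^s(z)$ meets $\{a=0\}$ transversally. By absolute continuity and Hopf's argument, a neighbourhood of $w$ lies, modulo a null set, in one ergodic component.

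The support of the complement of this component does not contain $U$, so that complement is null. The flow is ergodic, and it is Bernoulli by [KB]. ∎

## 5. Proof of Theorem A

Let $M$ be a closed connected block manifold of dimension at most $n$. Let $M_0$ be the set of points at which no factor lies in its cap.

**Lemma 5.1.** *Conditions (D1) and (D2) hold.*

*Proof.* The curvature is nonpositive on $M_0$. A path can be perturbed off the centres of the scatterers, which have codimension two, and then pushed radially out of the caps. So $M_0$ is connected.

Along a geodesic, $\frac d{dt}\langle J,J'\rangle$ is the sum over the factors of
$$|J_i'|^2-K_i\,|J_i\wedge v_i|^2,\tag{5.1}$$
where $K_i$ is the Gauss curvature of the factor (zero for Euclidean factors). A term is nonnegative unless its factor is in the cap. Between two visits to $M_0$, every passage of a factor through its cap is complete, so it contributes a nonnegative amount by Lemma 2.1. If the total is zero, each $J_i'$ vanishes outside its cap, and Lemma 2.1(3) gives $|J(a)|=|J(b)|$. This proves (D2).

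Let $A$ be the set of vectors whose geodesics miss $M_0$. Let $a_T(v)$ count the factors that are currently in a cap passage of duration at most $T$. Let $b(v)\le n/2$ count the factors in a flat cylinder. By Lemma 2.1(1) and the choice of $r_1$, each cap passage is followed by a cylinder passage at least $n$ times as long. Averaging over long orbit segments gives
$$n\int_Aa_T\,d\mu\le\int_Ab\,d\mu\le\tfrac n2\,\mu(A).$$
Almost every cap passage is finite, so $\lim_{T\to\infty}a_T\ge1$ almost everywhere on $A$. Hence $\mu(A)=0$. ∎

Let $Z$ be the closed invariant set of vectors whose geodesics carry a nonzero perpendicular parallel Jacobi field.

Along almost every geodesic $\gamma$, all passages through scatterers are finite and no block component of $\dot\gamma$ ever vanishes. Indeed, a failure persists on a time interval, so it occurs at a rational time, and for each fixed time it is a null condition.

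Let $J$ be neutral along a typical geodesic. Each passage through a scatterer starts in negative curvature. By (5.1), $J_i$ is then a constant multiple of $v_i$ throughout the passage. Thus, almost everywhere, $N$ is exactly the space of perpendicular parallel Jacobi fields. It is orthogonal to $E^s$ and $E^u$, since the inner product of a Jacobi field with a parallel Jacobi field is affine in $t$.

**Lemma 5.2.** *Suppose $\mu(Z)>0$, and let $K=\operatorname{supp}(\mu|_Z)$. For typical $w\in Z$, the space $N(w)\oplus\mathbb Rw\subset TM$ has an orthonormal basis $e_1,\dots,e_q$ such that the parallel translates of $w$ along each geodesic $\exp(se_i)$ lie in $K$.*

*Proof.* Call a subspace $E$ *adapted* to $w$ if its parallel translate along $\gamma_w$ is a sum of blocks at all times. Then the projection $w_E$ extends to a parallel Jacobi field.

Conversely, let $P$ be a parallel Jacobi field along a typical geodesic. On each block $\mathsf b$ we have $P_{\mathsf b}=\lambda_{\mathsf b}\dot\gamma_{\mathsf b}$. These ratios are constant in time, and the two lines that merge into the plane of a scatterer have the same ratio. So the sum of the blocks with a given ratio is adapted.

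Adapted subspaces are closed under intersections and orthogonal complements. Hence the vectors $w_E$, for the minimal nonzero adapted $E$, form an orthogonal basis of $N(w)\oplus\mathbb Rw$. We show that their normalizations work, by a version of Mautner's argument.

Let $Y$ be the compact set of pairs $(x,E)$, where $E$ is a proper nonzero sum of blocks at $x$. In each model surface, continue the flat cone metric and its cross slightly into the scatterer. Enlarge $Y$ to an open manifold $\widetilde Y$ by allowing $E$ to meet a surface factor in a line of this extended cross. The projection $\widetilde Y\to M$ is a local diffeomorphism.

Give $\widetilde Y$ the extended flat metric on those factors that $E$ meets in a line, and the original metric on the others. Then $E\oplus E^\perp$ is a parallel splitting of $T\widetilde Y$. Along $Y$ the new metric agrees with the old one to infinite order. So geodesics of $\widetilde Y$ that stay in $Y$ correspond to geodesics of $M$ with a proper nonzero adapted subspace. Let $\Lambda\subset T\widetilde Y$ be the closed cone of their velocities, and put $\Lambda_1=\Lambda\cap\{|v|\le1\}$.

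Let $\psi^s$ be the local flow on $T\widetilde Y$ that runs the geodesic flow in the $E$-factor only. It preserves norms and Liouville volume. It is defined on $\Lambda_1$ for $|s|\le s_0$, for some $s_0>0$. Put $\sigma_\epsilon v=v+\epsilon v_E$. The local product structure gives
$$g^t\sigma_\epsilon v=\sigma_\epsilon\psi^{\epsilon t}g^tv\qquad(v\in\Lambda_1,\ |\epsilon t|\le s_0).$$
Fix $|s|\le s_0$ and take $t=s/\epsilon$. Since $g^t$ preserves $\Lambda$, $\Lambda_1$ and volume,
$$\operatorname{vol}\{v\in\Lambda_1:\sigma_\epsilon\psi^sv\notin\Lambda\}\le\operatorname{vol}\{v\in\Lambda_1:\sigma_\epsilon v\notin\Lambda\}.$$
The right side tends to zero with $\epsilon$, by continuity of the action of $\sigma_\epsilon$ on $L^1_{\rm loc}$. Since $\Lambda$ is closed, Fatou's lemma gives $\psi^sv\in\Lambda$ for almost every $v\in\Lambda_1$.

By homogeneity and iteration, the support of $\operatorname{vol}|_\Lambda$ is invariant under $\psi^s$ for all $s$. Its unit vectors project into $K$, and it contains all lifts to $\Lambda$ of a typical $w$. The $\psi$-orbit of such a lift projects to the parallel translates of $w$ along $\exp(sw_E)$. ∎

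**Proposition 5.3.** *If (D3) holds and $U\not\subset Z$, then the geodesic flow of $M$ is Bernoulli.*

*Proof.* Suppose $\mu(Z)>0$, and take $A=Z$. Let $\varphi$ be a test function at $v$, and let $w_k\to v$ be given by Lemma 4.3. Pass to a subsequence along which the bases of Lemma 5.2 converge.

For each limit vector $e$, the translates of $v$ along $\exp(se)$ lie in $K$. So $d\varphi_v(e,0)=0$, and $\|d\varphi|_{N(w_k)}\|\to0$. Since $N\perp E^s$, we get $\|d\varphi|_{L^s(w_k)}\|\to0$. The same argument applies to $L^u$.

By (∗), $U\subset K\subset Z$, a contradiction. So $Z$ is null, and Theorem 4.6 applies. ∎

*Proof of Theorem A.* Embed $M$ in $\mathbb R^{n+k}$, for large $k$, with tubular neighbourhood $M\times\mathbb R^k$. The $k$ unit spheres $\mathbb S_a\subset\mathbb R^k$ centred at the standard basis vectors are in general position and pass through $0$. So $M$ is a component of $\bigcap_a(M\times \mathbb S_a)$.

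Add $n$ further spheres, keeping general position, that have a common point $p\in M$. By Theorem 3.1, $M$ becomes a block manifold with $n$ walls in general position through $p$. Their signed distances $y_1,\dots,y_n$ are defined on $\delta$-collars and are coordinates on a flat cube $C$ about $p$.

For $1\le i<n$ we choose a small closed disc $B_i$ in the $(y_i,y_{i+1})$-square. We replace it by a scatterer throughout the product neighbourhood of the intersection of walls $i$ and $i+1$. If $B_i$ and $B_{i+1}$ have disjoint projections to the $y_{i+1}$-axis, then any two replacements are disjoint or involve disjoint pairs of coordinates. The result is again a block manifold.

To place the discs, follow a geodesic in $C$ with direction $(1,\dots,1)$. Centre $B_1$ on its projection. The geodesic crosses that scatterer radially and emerges with the same velocity. Further along, centre $B_2$ on its projection, and so on. Discs that are small compared with their spacing have disjoint projections.

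Along this geodesic, the components of a parallel Jacobi field satisfy $J_i=J_{i+1}$ for all $i$. So the field is tangential, and $U\not\subset Z$.

Finally, take a point of $C$ whose coordinates avoid all projections of the discs. The $(y_i,y_{i+1})$-surface through it meets only scatterer $i$. Loops in this surface that enclose small parts of the negatively curved annulus generate all rotations of the $(y_i,y_{i+1})$-plane. These rotations generate $SO(n)$, so (D3) holds. Proposition 5.3 applies. ∎

## 6. Proof of Theorem B

The Pontryagin forms of a block manifold vanish, so $\mathbb{CP}^2$ is not one. We need caps that cross without forming a Riemannian product. Take $n=4$.

Let $P$ be a polygon with $k\ge3$ sides. Label the sides by vectors $\lambda_a\in\mathbb Z^2$ so that adjacent labels form a basis. Put $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$. Let $M$ be obtained from $P\times\mathbb T^2$ by collapsing the circles in direction $\lambda_a$ over side $a$.

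The triangle with labels $(1,0),(0,1),(1,1)$ gives $\mathbb{CP}^2$. By [OR], the labels determine a smooth $\mathbb T^2$-manifold up to equivariant diffeomorphism, and every connected sum in Theorem B arises in this way.

### 6.1 The metric

In the unit square tiling of the plane, take the open discs of radius $0.4$ about the vertices and of radius $0.25$ about the centres. Their closures are disjoint. A line that avoids the first family is parallel to an axis, and then it meets the second. By compactness this *pattern* has finite horizon: for some $h$, every segment of length $h$ meets a disc. Put $d=r_0+h+3$.

Build $P$ by gluing $k$ squares around a vertex. Subdivide, and replace an interior square by the other five faces of a cube. Subdivide finely again and rescale the tiles to unit size. We can arrange the following.

- The sides have length $L>4d+6r_0$. If $\rho_a$ is the distance to side $a$, the strips $\{\rho_a\le d\}$ are flat rectangles that overlap only in the corner squares.
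- Away from these strips, $P$ contains a flat cylinder with axial coordinate $y$.
- This cylinder contains two closed bands $R_1,R_2$ of width $h+2$, at distance at least $h+3$ from each other and from its ends.

Replace by a *base scatterer* each disc of the pattern on $P$ whose closure misses the bands and the sets $\{\rho_a\le r_0+1\}$. This removes all cone points.

Let $W=1/\sin^2u-1$, which vanishes on $[r_0,\infty)$. Fix $\kappa\ge\max(4\pi^2,\,2\max_a|\lambda_a|^2)$. Define a metric on $M$ by the Hamiltonian
$$2H=|p_x|_P^2+\kappa|p_\theta|^2+\sum_aW(\rho_a)\,c_a^2,\qquad c_a=p_\theta\cdot\lambda_a .\tag{6.1}$$
Near the corner between sides $a$ and $b$, write $\theta=\alpha_a\lambda_a+\alpha_b\lambda_b$. Use $(\rho_a,\alpha_a)$ and $(\rho_b,\alpha_b)$ as polar coordinates on $\mathbb R^2\times\mathbb R^2$. Then (6.1) is the cometric of a product of two capped cylinders, plus the smooth nonnegative form $\kappa|p_\theta|^2-c_a^2-c_b^2$; this is a Cheeger deformation. The same description applies along the sides. So the metric is smooth and positive definite on $M$. We call the sets $\{\rho_a\le r_0\}$ *toric caps*.

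Over $R_j$, the flat $(y,\theta_j)$-cylinder is a Riemannian factor. Its circumference is $2\pi/\sqrt\kappa\le1$. Scale the pattern by this number, and replace by *$j$-scatterers* the discs whose closures lie in the interior of this cylinder. Every geodesic that enters the interior of $R_j$ from outside then meets a $j$-scatterer.

This is the final metric. Let $M_0$ be the complement of all caps, toric or not.

### 6.2 Conditions (D1)–(D3)

The set $M_0$ is connected and nonpositively curved. Its holonomy contains the rotations of the base plane and of the two planes $(y,\theta_j)$. These generate $SO(4)$, so (D3) holds.

**Proof of (D2).** Away from the toric caps, the proof of Lemma 5.1 applies. So consider a segment near $\partial P$ with endpoints in $M_0$.

The momentum $p_\theta$ is constant, and the two flat base coordinates $x_1,x_2$ move independently. While $x_i=\rho_a$ is in its cap, define $\alpha$ by $\dot\alpha=(W+1)c_a$. Then $(\rho_a,\alpha)$ is a geodesic of the cap of §2. Put $Q_a=\delta x_i\,\delta p_i+\delta\alpha\,\delta c_a$. Since $\dot\theta=\kappa p_\theta+\sum Wc_a\lambda_a$, we have
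$$\frac d{dt}(\delta x\cdot\delta p_x+\delta\theta\cdot\delta p_\theta)=\sum_{\text{in cap}}\dot Q_a+\sum_{\text{not in cap}}\delta p_i^2+\Big(\kappa|\delta p_\theta|^2-\sum_{\text{in cap}}\delta c_a^2\Big).$$
At the endpoints, the differentiated quantity equals $\langle J,J'\rangle$. The bracket is nonnegative, and each $Q_a$ has nonnegative increment over a passage, by Lemma 2.1. This proves the inequality. Geodesics through the poles follow by continuity.

If equality holds, then $\delta p=0$ initially. The variation is then a translation of the initial position, and it only shifts each passage in time. So the components of $J$ at the two endpoints agree, except that $\delta x_i$ changes sign at each passage, as $\dot x_i$ does. This proves (D2).

The next lemma completes (D1).

**Lemma 6.1.** *Almost every geodesic meets a base scatterer, and does not stay over one band for a half-line of time.*

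*Proof.* Close up the $(y,\theta_j)$-cylinder of $R_j$ to a torus. Its geodesic flow is ergodic by Proposition 5.3. This gives the second statement.

Suppose a geodesic is outside a band, within distance $1$ of it, and has $\dot y\neq0$. In one time direction it moves away from the band and meets a base scatterer. By the finite horizon property, it therefore remains to exclude geodesics that stay in the strips $\{\rho_a\le d\}$ forever.

Along such a geodesic, each of the two base coordinates has a constant speed outside the caps. Discarding a null set, assume both speeds are positive. A visit to strip $a$ with normal speed $\sigma_a$ lasts at most $(2d+6r_0)/\sigma_a$.

When the geodesic leaves strip $a$, it is in an adjacent strip $b$. It must reach the far corner square before leaving strip $b$. Hence
$$(L-2d)/\sigma_a\le(2d+6r_0)/\sigma_b,$$
so $\sigma_b<\sigma_a$. When it leaves strip $b$, the same reasoning gives $\sigma_a<\sigma_b$. This is a contradiction. ∎

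### 6.3 The neutral space vanishes

For $I\subset\{1,2\}$, let $A_I$ be the set of vectors whose geodesics enter the interior of $R_j$ exactly for $j\in I$.

Let $J$ be neutral along a typical geodesic of $A_I$. On flat stretches, consider the four ratios of the components of $J$ to those of $\dot\gamma$. They are preserved by toric caps (§6.2) and by scatterers (§5), and each scatterer forces its two ratios to be equal. By Lemma 6.1,
$$N\subset\mathbb RX+\operatorname{span}\{(\partial_{\theta_j},0):j\notin I\}.\tag{6.2}$$
So $N=0$ almost everywhere on $A_{\{1,2\}}$. By Theorem 4.6, the following lemma completes the proof of Theorem B.

**Lemma 6.2.** *If $I\ne\{1,2\}$, then $\mu(A_I)=0$.*

*Proof.* Suppose otherwise, and let $K=\operatorname{supp}(\mu|_{A_I})$. Let $G$ be the torus of translations in the coordinates $\theta_G=(\theta_j)_{j\notin I}$, with momentum $p_G$. The set $K$ is $G$-invariant, and $p_G$ is a first integral on it.

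Let $M_I$ be $M_0$ with the parts over $R_j$, $j\notin I$, removed. The $G$-orbits form a flat Riemannian factor of $M_I$. Let $O$ be the set of unit vectors over $M_I$ that are not tangent to this factor. On $O$ we have $\kappa|p_G|^2<1$.

We claim that test functions at points $v\in K\cap O$ annihilate horizontal vectors. Restrict such a function $\varphi$ to the slice $\{\theta_G=\theta_G(v)\}$ and extend it $G$-invariantly. This does not change $d\varphi_v$. Let $B\subset O$ be the $G$-saturation of a small closed ball about $v$. It contains no half-orbit.

Let $\|\xi\|_G$ be the norm of $\xi=(J,J')$ after deleting the $\theta_G$-components of $J$. The weak stable leaf of a typical $w\in A_I\cap B$ lies in $K$, so $p_G$ is constant on it. Hence $|Q|\le\|\cdot\|_G^2$ on its tangent spaces in $B$. There $Q$ vanishes only on $\mathbb RX$, and $\|X\|_G>0$. So $\|\cdot\|_G$ is a Riemannian metric on this part of the leaf.

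Repeat the gradient ascent of Lemma 4.3 in the weak stable leaf, with this metric. We get a path $c=g^\tau\bar c$ in $B$ of finite $\|\cdot\|_G$-length, and Lemma 4.2 supplies a time $T$. To see that the path stays in a compact part of the weak leaf, we must show that $\tau$ is bounded.

The geodesic segments from $c(s)$ to $g^T\bar c(s)$ vary continuously and have endpoints over $M_0$. They cross the boundaries of the toric caps transversally, since a geodesic tangent to such a boundary stays in it. So they have a fixed number of toric cap passages.

Compared with free motion, a passage adds $\beta\lambda_a$ to $\theta$, where $\beta=\int Wc_a\,dt$. Modulo $2\pi$, $\beta$ extends to a continuous function of $c_a/\sigma\in\mathbb R$, where $\sigma$ is the radial speed at entry. Since $Wc_a^2\le\sigma^2$, Lemma 2.1(1) gives $|\beta|\le6r_0\sigma/|c_a|$. So $\beta$ has a bounded continuous lift to $\mathbb R$. As $g^T\bar c$ has finite length, a continuous lift of $\theta_G$ satisfies
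$$\theta_G(c(s))=\kappa p_G\,\tau(s)+O(1).$$

The contact form vanishes on stable leaves. Evaluating it on $\dot c$ gives
$$\frac{d\tau}{ds}=p_G\cdot\frac{d}{ds}\theta_G(c(s))+O(\|\dot c\|_G).$$
Therefore $\tau=\kappa|p_G|^2\tau+O(1)$, and $\tau$ is bounded.

The ascent thus reaches a point where $|d\varphi|\le\epsilon\|\cdot\|_G$ on the tangent space of the weak leaf. After perturbing to a typical point, the same holds with $2\epsilon$ on $E^s\oplus\mathbb RX$. Neither side changes when we add a vector tangent to the $G$-orbit. By (6.2), the inequality holds on $L^s$.

Translating by $G$, we may assume that these points tend to $v$. The same argument applies to $L^u$, and Lemma 4.4 proves the claim.

By Lemma 4.5, $K\cap O$ is invariant under parallel transport in $M_I$. By Lemma 6.1, it contains a vector with nonzero base component, based in the negatively curved annulus of a base scatterer. Holonomy in that annulus rotates the base component arbitrarily.

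Now transport this vector, avoiding all $1$- and $2$-scatterers, to a point just outside a band $R_j$ with $j\notin I$. For a suitable initial rotation, it points into the band. Its geodesic then enters the interior of $R_j$, which no geodesic of $K$ does. This contradiction proves the lemma, and Theorem B. ∎
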